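\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb F}
\newcommand{\KK}{\mathbb K}
\newcommand{\OO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\vv}{\mathbf v}
\newcommand{\uu}{\mathbf u}
\newcommand{\pp}{\mathfrak p}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
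\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title{A mass formula for vector bundles on surfaces and Manin's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an asymptotic Siegel mass formula for vector bundles of every rank on every smooth projective surface over a finite field. For moduli spaces of stable bundles on a curve over a global function field, we deduce the Manin--Peyre conjecture in rank at most three, and the upper bound with Peyre's constant in every rank.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Vector bundles on a curve over a finite field can be counted exactly: Siegel's formula gives their mass as a product of zeta values \cite{HN,DR}. Much less is known on a surface. G\"ottsche settled rank one \cite{Got}, and Yoshioka treated the plane and ruled surfaces \cite{Yos94,Yos96}. For an arbitrary surface, Coskun and Woolf conjectured that the Betti numbers of the moduli spaces stabilize as $c_2\to\infty$ \cite{CW}. This suggests an asymptotic mass formula over each finite field, although it does not imply one. We prove that formula in every rank.

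Let $X$ be a smooth projective geometrically connected surface over $\FF_q$. For a dense open $U\subset X$, and a rank $r$ bundle $\cG$ on an effective divisor $Y$, put
\[
\kappa_r(U)=\zeta_U^*(2)\,\zeta_U(3)\cdots\zeta_U(r),\qquad
m(\cG)=q^{(r^2-1)\chi(\OO_Y)}\,\frac{|H^0(\OO_Y)^\times|}{|\Aut\cG|}.
\]
Here $\zeta^*(a)=\lim_{s\to a}(1-q^{a-s})\zeta(s)$, and $m=1$ if $Y=0$.

\begin{theorem}[Mass formula]\label{mass}
Fix $r\ge2$, a polarization $H$, a line b$L$, an effective divisor $Y\ge0$, and a rank $r$ bundle $\cG$ on $Y$ with $\det\cG\cong L|_Y$. Let $E$ run over the slope semistable bundles of rank $r$ with $\det E\cong L$, $c_2(E)=n$ and $E|_Y\cong\cG$. Put $\Delta=2rn-(r-1)L^2$. There is $\epsilon>0$ such that, as $n\to\infty$,
\[
\sum_E\frac1{|\Aut E|}=\frac{q^{\Delta-(r^2-1)\chi(\OO_X)}}{q-1}\Big(\kappa_r(X\setminus Y)\,m(\cG)+O(q^{-\Delta^\epsilon})\Big).
\]
\end{theorem}

When $X$ is fibred over a curve, bundles on $X$ give rational points on the moduli space of bundles on the generic fibre. That space is a Fano variety, so the conjecture of Manin and Peyre \cite{FMT,Pey95,Pey12} predicts their number outside a thin set.

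\begin{theorem}[Theorem \ref{manin}]\label{intro}
Let $C$ be a curve of genus $g\ge2$ over a global function field $\KK$. Let $\cM$ be the moduli space of stable bundles on $C$ of rank $r\ge2$ with fixed determinant of degree prime to $r$. Remove from $\cM(\KK)$ the thin set of bundles $E$ having a $\KK$-rational subbundle $0\ne E'\subsetneq E$ with $\chi(E',E/E')\le0$.
\begin{enumerate}
\item For every $r$, the number of remaining points of given height is at most $1+o(1)$ times Peyre's prediction.
\item For $r\le3$, the Manin--Peyre asymptotic formula holds, and the points equidistribute with respect to the Tamagawa measure.
\end{enumerate}
\end{theorem}

Manin's conjecture over function fields is known for flag varieties \cite{Pey12}, for toric varieties \cite{Bou}, and in the range of the circle method; see the survey \cite{LT}. Recent work treats versions of it for del Pezzo surfaces of degree five \cite{BFG} and four \cite{DLTT,Tan}. For $\cM$, Castravet studied the components of the space of rational curves in rank two \cite{Cas}. Theorem \ref{intro} places no condition on $q$ or on the characteristic, and $C$ need not be isotrivial.

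The main point of the proof is the following. A section of a twist of $E$ presents $E$ as an extension of a sheaf of smaller rank. Lowering the rank in this way goes back to Serre's construction, and is used by Feyzbakhsh and Thomas on threefolds \cite{FT}. We count the extensions by Fourier duality, as Laumon does on curves \cite{Lau}. The zero frequency gives the expected answer. However, the trivial bound for the other frequencies can exceed it by a factor $q^{c\sqrt\Delta}$.

We do not estimate these frequencies directly. We show that their normalized sum satisfies a linear recurrence in $c_2$, up to a very small error. Crude bounds show that the sum is very small at slightly lower values of $c_2$, and the recurrence carries this smallness to the value we need. The recurrence comes from Weil's theorem in rank one, and it passes from each rank to the next.

To reach rational points, we must discard the bundles that are unstable on some fibre. Sums over such modifications were studied by Kapranov \cite{Kap}. We can discard them when $r\le3$. We expect Theorem \ref{intro}(2) to hold for $r\ge4$, but we do not prove the lower bound there; see Remark \ref{four}.

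\subsection{Outline of Paper}
Section \ref{prelim} collects standard facts. Section \ref{rankone} proves the recurrence in rank one, and Section \ref{bounds} proves the crude bounds. Theorem \ref{mass} is proved in Section \ref{formula}, and Theorem \ref{intro} in Section \ref{points}.

\subsection{Notation and conventions}
We assume that $H$ is very ample. We write $K$ for the canonical divisor of $X$, $\deg D=D\cdot H$, and $E(a)=E(aH)$. Sheaves on $X$ are torsion free, and semistable means slope semistable. The \emph{mass} of a set of isomorphism classes is $\sum1/|\Aut|$. The residue field of a closed point $x$ has $q_x$ elements.

Throughout, $N$ is a large parameter. The positive constants $c,C$ may change from line to line. They depend only on the fixed data and on the constants implied in the hypotheses. We write $A\lesssim B$ if $A\le q^{CN\log^2N}B$.

\section{Preliminaries}\label{prelim}

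\subsection{Semistable sheaves}
Write a numerical divisor class as $D=\mu(D)H+D^\perp$ with $D^\perp\cdot H=0$. Put $|D^\perp|^2=-(D^\perp)^2$ and $\|D\|=|\mu(D)|+|D^\perp|$.

A \emph{class} $\vv=(r,L,n)$ records rank, determinant and $c_2$. Put $\nu=L/r$, $\mu=\mu(\nu)$, and
\[
\br\vv=q^{-\chi(\vv,\vv)}=q^{\Delta-r^2\chi(\OO_X)},\qquad
\eta(\vv,t)=\frac{rH^2}2(\mu-t)^2-\frac\Delta{2r},\qquad \eta(\vv)=\eta(\vv,0).
\]
Call $\vv$ \emph{bounded} if $\|\nu\|=O(N)$ and $\Delta=O(N^2)$. There are $N^{O(1)}$ bounded classes of each rank. If $\vv$ is bounded and $\|D\|=O(N)$, Riemann--Roch gives
\begin{equation}\label{RR}
\chi(\vv(-D))=\eta(\vv,\mu(D))-\tfrac r2|D^\perp-\nu^\perp|^2+O(N).
\end{equation}
For a filtration with factors $A_i$ and $\nu_{ij}=\nu_i-\nu_j$, we have
\begin{equation}\label{filt}
\Delta=\sum_i\frac r{r_i}\Delta_i-\sum_{i<j}r_ir_j\nu_{ij}^2,\qquad
\chi(A_i,A_j)=\frac{r_ir_j}2\Big(\nu_{ij}^2+K\nu_{ij}-\frac{\Delta_i}{r_i^2}-\frac{\Delta_j}{r_j^2}\Big)+O(1).
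\end{equation}

We use the following consequences of Langer's results.

\begin{theorem}[\cite{Lan04,Lan06}]\label{langer}
Let $A,B$ be semistable of bounded rank.
\begin{enumerate}
\item $\Delta(A)\ge-C$.
\item If $\mu(A)\ge\mu(B)$, then $\hom(A,B(K))\le C$.
\item On a general curve in $|H|$, the Harder--Narasimhan slopes of $A$ differ by $O(1+|\Delta(A)|^{1/2})$.
\end{enumerate}
\end{theorem}

Let $t(E)$ be the largest $\mu(D)$ for which $\OO(D)$ embeds in $E^{**}$. We call such an $\OO(D)$ \emph{maximal}. Suppose that $E$ is bounded, that its Harder--Narasimhan slopes are $O(N)$, and that $\|D\|=O(N)$. Twisting down until no section remains, and using (3) at each step, gives
\begin{equation}\label{h0}
h^0(E^{**}(D))\le CN\big(1+\max(0,t(E)+\mu(D))\big).
\end{equation}

\subsection{Counting sheaves}
By Serre duality, the groupoid of extensions of a fixed $F$ by a fixed $A$ has mass
\begin{equation}\label{ext}
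|\Ext^1(F,A)|/|\Hom(F,A)|=q^{-\chi(F,A)+\hom(A,F(K))}.
\end{equation}

\begin{theorem}[\cite{Got,Yos94}]\label{quot}
The quotients of a rank $r$ bundle with finite support in a set $U$ of closed points, counted by length, have generating function
\[
\prod_{x\in U}\prod_{a\ge1}\prod_{b=1}^r\big(1-q_x^{ra-b}u^{a\deg x}\big)^{-1}.
\]
\end{theorem}

In particular a bundle has $O(q^{(r+1)\ell})$ subsheaves of colength $\ell$. Passing from such a subsheaf to the bundle divides $\br\vv$ by $q^{2r\ell}$ and adds $\ell$ to $\eta(\vv,t)$.

\subsection{Curves on $X$}
For an effective divisor $D$ we have $\|D\|\le C\deg D$, and restriction to a curve in $|H|$ gives
\begin{equation}\label{line}
h^0(D)\le\tfrac12\mu(D)^2H^2+C(\deg D+1).
\end{equation}
So there are at most $q^{Cd^2}$ effective divisors of degree $d$. Intersecting $D$ with a general combination of the forms $x_a^{q^j}x_b-x_ax_b^{q^j}$ gives
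\begin{equation}\label{mult}
\sum_{x\in X(\FF_{q^j})}\operatorname{mult}_xD\le(q^j+1)\deg D.
\end{equation}

The next lemma is a simple case of Poonen's sieve \cite{Poo}.

\begin{lemma}\label{sieve}
Let $Y$ be effective of degree $O(\log N)$. Let $\cG$ be a bundle on $Y$ of rank at least two and of degree $O(N\log N)$ on each component. Suppose that $\cG(-d)$ is globally generated for some $d\ge cN$. Then at least a fraction $1/N$ of the sections of $\cG$ vanish nowhere.
\end{lemma}

\begin{proof}
Sections surject onto every subscheme of length at most $d$. Call a point small if $q_x\le\sqrt N$. The small points of $Y$ have total degree less than $d/2$, so a random section $s$ is nonzero at all of them with probability at least $c/\log N$. Given this, $s$ vanishes at another point of degree at most $d/2$ with probability at most $\sum_{x\in Y,\ q_x>\sqrt N}q_x^{-2}=o(1)$.

For the remaining points, fix a component of $Y$ and a section $s_0$ of $\cG(-d)$ that is nonzero on it. Except with probability $q^{-d}$, the section $s\wedge s_0$ is nonzero there and has $O(N\log N)$ zeros. Adding $fs_0$ to $s$, with $f\in H^0(\OO(d))$ random, does not change $s\wedge s_0$. At a zero of degree greater than $d/2$ where $s_0\ne0$, the result vanishes with probability at most $q^{-d/2}$. The same bound holds at each of the $O(N\log N)$ zeros of $s_0$ of such degree.
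\end{proof}

\section{Calculation in rank one}\label{rankone}
In this section we count finite subschemes of a curve that moves in a large linear system.

\subsection{Ideals containing a curve germ}
For $f\in R=\FF_Q[[x,y]]$, let $\mathsf Z_f(u)=\sum u^{\dim R/I}$, summed over the ideals of finite colength containing $f$. Part (1) below reflects the cells of Ellingsrud and Str\o mme \cite{ES}.

\begin{lemma}\label{local}
\begin{enumerate}
\item $\mathsf Z_{x^e}(u)=\prod_{i=1}^e(1-Q^{i-1}u^i)^{-1}$.
\item Let $f$ have multiplicity $m\ge1$, let $0<\theta\le1/10$, and let $0\le u\le Q^{-1+\theta/4m}$. Then $\log\mathsf Z_f(u)\le CmQ^{\theta-1}/(\theta\log Q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $A=\FF_Q[[x]]$, and let $V=\bigoplus_{i=1}^\rho A/x^{\lambda_i}$ for a partition $\lambda$ with $\rho$ parts. Ideals with $R/I\cong V$ as $A$-modules correspond to the orbits, all free, of $\Aut V$ on pairs consisting of a nilpotent endomorphism $y$ and a cyclic vector. Both conditions are tested on $V/xV$. The image of $\Aut V$ there is a parabolic subgroup, and it acts simply transitively on the admissible pairs modulo $x$. So there are $Q^{|\lambda|-\rho}$ such ideals. This proves (1).

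For (2), choose coordinates so that $x=0$ meets $f=0$ with multiplicity $k\le2m$. To find them, blow up repeatedly, each time at a rational point of least multiplicity lying on only the newest exceptional curve. The multiplicity at least halves at each step. We may now take $f$ monic of degree $k$ in $y$.

Lift $y$ to a random $\rho\times\rho$ matrix $\tilde y$ preserving $\bigoplus x^{\lambda_i}A$. Given the pair modulo $x$ and the other entries, the diagonal entries $c_i$ are independent and uniform in cosets of $xA$. If $f\in I$, then $|\det f(\tilde y)|\le Q^{-|\lambda|}$. The polynomial $\det f(\tilde y)$ has degree $k$ in each $c_i$, and the coefficient of $\prod c_i^k$ is one.

For a monic polynomial $P$ of degree $k$ in one variable, H\"older's inequality bounds the mean of $|P|^{-\theta/k}$ on a coset of $xA$ by the mean of $|c|^{-\theta}$ on $xA$. The latter is $Qz$, where
\[
z=Q^{\theta-1}\frac{1-Q^{-1}}{1-Q^{\theta-1}}\le\min(2Q^{\theta-1},\,2/3).
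\]
Integrating one $c_i$ at a time, we find that $f\in I$ with probability at most $(Qz)^\rho Q^{-\theta|\lambda|/k}$. Hence $\mathsf Z_f(u)\le\prod_{i\ge1}(1-zQ^{-i\theta/4m})^{-1}$, which gives (2).
\end{proof}

Take $\theta=1/(10\deg x)$ at each point $x$ and use \eqref{mult}. For every effective divisor $D$ we obtain
\begin{equation}\label{trivial}
\#\Hilb^n(D)(\FF_q)\le q^n(n+2)^{C\deg D}.
\end{equation}

\subsection{The recurrence}
Put $G=\lfloor N^{1/10}\rfloor$ and $\Pi(z)=\prod_{j=1}^G(1-z^j)^{G+1}$. Let $z$ act on sequences by $(ze)_n=e_{n-1}$.

\begin{lemma}\label{extra}
Let $(e_n)$ be defined on an interval of length at most $N^2$. Suppose that $|e_n|\le\varepsilon$ for the first $\deg\Pi$ terms and $|(\Pi e)_n|\le\varepsilon$ afterwards. Then $|e_n|\le q^N\varepsilon$ throughout.
\end{lemma}

\begin{proof}
Extend $e$ by zero to the left and write $e=\Pi^{-1}\Pi e$. Up to degree $N^2$, the coefficients of $\Pi^{\pm1}$ are $N^{O(G^2)}$.
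\end{proof}

\begin{proposition}\label{base}
Let $\mu(L)\asymp N$. Let $Y$ be an effective divisor and $W$ a finite subscheme, with $|L^\perp|$, $\deg Y$ and $\operatorname{length}(W)/N$ all $O(N^{1/20})$. Let $\psi(s,Z)$ have absolute value at most one and depend only on $s$ and on the part $Z_Y$ of $Z$ supported on $Y$. Suppose that it vanishes unless the support of $Z_Y$ has degree at most $2N^{1.1}$. Put
\[
e_n=q^{-h^0(L)-n}\sum_{0\ne s\in H^0(L)}\ \sum_{\substack{Z\in\Hilb^n(X)(\FF_q)\\ sI_W\subset I_Z\otimes L}}\psi(s,Z).
\]
Then $(\Pi e)_n=O(q^{-cN^{1.1}})$ for $n\asymp N^2$.
\end{proposition}

\begin{proof}
Let $C_s$ be the divisor of $s$, and fix a curve $D_W\supset W$ of degree $O(N^{0.53})$. Every $Z$ in the sum lies in $C_s+D_W$. Call $s$ \emph{ordinary} if $C_s=C'+C''$, where $C'$ is geometrically integral with multiplicities at most $N^{0.6}$, and $\deg C''\le G$.

\textbf{Step 1: The other sections.}
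We have $h^0(L)=\mu(L)^2H^2/2+O(N)$. By \eqref{line}, the sums of two effective divisors of degree greater than $G$ form a fraction $q^{-cGN}$ of $|L|$. Every other member has an $\FF_q$-irreducible component $C'$ with $\deg(C_s-C')\le G$.

If $C'$ has $f\ge2$ geometric components, it is determined by one of them. By \eqref{line} there are at most $q^{h^0(L)/f+O(N)}$ possibilities. If $C'$ is geometrically integral, a point of multiplicity greater than $N^{0.6}$ has degree $O(N^{0.8})$ by the genus formula. Such a point imposes at least $N^{1.2}/2$ conditions, because $L$ separates jets of order $cN$.

So the sections that are not ordinary form a fraction $q^{-cN^{1.1}}$. By \eqref{trivial} we may discard them.

\textbf{Step 2: Ordinary sections.}
Fix an ordinary $s$, and let $U(z)=\sum_Z\psi(s,Z)(z/q)^{\operatorname{length}Z}$. Put $\delta=N^{-0.7}$. We claim that $\Pi U$ is holomorphic and at most $q^{N^{1.2}}$ on $|z|\le q^\delta$. Cauchy's estimate then finishes the proof, since $\delta n\asymp N^{1.3}$.

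The series $U$ is a product of a factor for $Z_Y$, factors at the \emph{special} points, and factors at the remaining points of $C_s$. Here a point outside $Y$ is special if it lies in $W$ or is singular on $(C_s)_{\rm red}$.

Consider any set of $O(N^2)$ points. Apply Lemma \ref{local}(2) to $C_s+D_W$, with $\theta=1/(10\deg x)$ if $\deg x\le N^{1/20}$ and $\theta=1/10$ otherwise. By \eqref{mult}, the product of the local series over the set converges absolutely on the disc and is at most $q^{CN\log N}$. This bounds the special factors. There are $q^{O(N^{1.1})}$ possible supports for $Z_Y$, so its factor is $q^{O(N^{1.1})}$.

Let $\Gamma\not\subset Y$ be a component of $C_s$, with multiplicity $e$ and with $f$ geometric components. Then $ef\le G$. Let $\Gamma^\circ$ be the complement in $\Gamma$ of $Y$ and the special points. By Lemma \ref{local}(1), it contributes $\prod_{i\le e}Z(\Gamma^\circ,z^i/q)$, where $Z(\Gamma^\circ,\cdot)$ is its zeta function. We have
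\[
\log\big((1-z^{if})Z(\Gamma^\circ,z^i/q)\big)=\sum_{j\ge1}\frac{z^{ij}}j\Big(q^{-j}\#\Gamma^\circ(\FF_{q^j})-f\,1_{f\mid j}\Big).
\]
The bracket is $O(\min(N,N^2q^{-j/2}))$, by \eqref{mult} and Weil's theorem. So the sum is $O(N\log N)$ on the disc. There are at most $G+1$ pairs $(\Gamma,i)$, and the product of their factors $1-z^{if}$ divides $\Pi$. The claim follows.
\end{proof}

\section{Bounding masses}\label{bounds}
In this section we prove upper bounds that lose a factor $q^{O(N\log^2N)}$.

\subsection{Bounding sheaves}

\begin{lemma}\label{numerical}
Let a bounded sheaf $E$ have a filtration with semistable factors $A_1,\dots,A_k$, where $k\ge2$ and all $\mu_i\ge0$. Suppose that $\mu_i\ge\mu_j$ whenever $i<j$ and $r_i>1$. Then the $A_i$ are bounded, and
\[
\sum_{i<j}\chi(A_i,A_j)\le\ch_2(E)-\frac{H^2}2\sum_{i<j}r_ir_j\mu_i\mu_j+O\big(N+h^0(E)+|\nu^\perp|^2\big).
\]
\end{lemma}

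\begin{proof}
Boundedness follows from \eqref{filt} and Theorem \ref{langer}(1). Put $e_j=\ch_2(A_j)$. Up to $O(N)$, the left side is $\sum(r-r_j)e_j-\sum_{i<j}c_1(A_i)c_1(A_j)$. By the Hodge index theorem, the second sum is at least $H^2\sum_{i<j}r_ir_j\mu_i\mu_j-\frac12|r\nu^\perp|^2$.

Each step of the filtration has $h^2\le C$. So all partial sums of the $e_j$ are at most $h^0(E)+O(N)$. Put $\rho_j=\max_{i\le j}r_i$. The numbers $r-\rho_j$ are nonincreasing and at least one, so partial summation gives
\[
\sum(r-\rho_j)e_j\le\ch_2(E)+O(N+h^0(E)).
\]
If $\rho_j=r_i>r_j$, then Theorem \ref{langer}(1) gives $(\rho_j-r_j)e_j\le\frac12H^2r_ir_j\mu_j^2+C$, and $\mu_j\le\mu_i$. Add these inequalities.
\end{proof}

\begin{proposition}\label{crude}
Let $\vv$ be bounded.
\begin{enumerate}
\item The semistable sheaves of class $\vv$ have mass $\lesssim\br\vv$.
\item If $r\ge2$, those with $t(E)=t$ have mass $\lesssim\br\vv q^{\eta(\vv,t)}$.
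\item Suppose that $\mu\ge cN$. The unstable sheaves of class $\vv$ with $\mu_{\min}\ge a\ge0$ and $h^0\le b$ have mass $\lesssim\br\vv q^{C(b+|\nu^\perp|^2)-caN}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on $r$. Rank one is Theorem \ref{quot}. By \eqref{ext}, Theorem \ref{langer}(2) and induction, the unstable sheaves with a given bounded Harder--Narasimhan type have mass
\begin{equation}\label{stratum}
\lesssim\br\vv\,q^{\sum_{i<j}\chi(A_i,A_j)}.
\end{equation}
So (3) follows from Lemma \ref{numerical}.

Let $E$ be a semistable bundle with a maximal subsheaf $\OO(D)$. Let $F=E/\OO(D)$ have class $\uu$. Riemann--Roch gives $t=t(E)=O(N)$. After a twist we may assume that $\nu^\perp=O(1)$ and $0\le t<1$. Then $h^0(E)=O(N)$, so
\begin{equation}\label{eta}
\eta(\vv,t)=\ch_2(E)+O(N)\le CN.
\end{equation}
Lemma \ref{numerical} applies to $\OO(D)$ followed by the Harder--Narasimhan factors of $F$, whose slopes are at least $\mu(E)$. In particular $\|D\|=O(N)$. By \eqref{h0},
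\[
\hom(\OO(D),F(K))\le h^0(E(K-D))+h^1(K)=O(N).
\]
Hence, by \eqref{ext}, the bundles $E$ for which $F$ lies in a set $\mathcal S$ have mass
\begin{equation}\label{step}
\lesssim\br\vv\,q^{\chi(\vv(-D))}\,\operatorname{mass}(\mathcal S)/\br\uu.
\end{equation}
Together with \eqref{stratum} and Lemma \ref{numerical}, this gives (2) for bundles. Then \eqref{eta} gives (1) for bundles. Subsheaves of colength $\ell$ contribute an extra factor $O(q^{-(r-1)\ell})$ in (1) and $O(q^{-(r-2)\ell})$ in (2), and $\ell=O(N^2)$.
\end{proof}

The proof also shows that, if $\mu-t\ge cN$, the semistable bundles for which $F$ is unstable have mass at most $\br\vv q^{-cN^2}$.

\subsection{Bounding sections}

\begin{proposition}\label{sections}
Let $r\ge2$ and $0<\beta<1$. Let $\vv$ satisfy $\mu\asymp N$ and $|\nu^\perp|^2+|\eta(\vv)|=O(N^{1+\beta})$. Consider the pairs $(E,s)$ with $E$ semistable of class $\vv$, $t(E)=t\le N^\beta$, and $0\ne s\in H^0(E^{**})$. Their mass is $\lesssim\br\vv q^{\eta(\vv)}$. If $r\ge3$ and $t\ge0$, it is also $\lesssim\br\vv q^{2|\eta(\vv)|-ctN}$.
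\end{proposition}

\begin{proof}
First let $E$ be a bundle, with $\OO(D)$, $F$ and $\uu$ as above. Sections of $\OO(D)$ exist only if $t\ge0$. By \eqref{line} and Proposition \ref{crude}(2), they contribute $\lesssim\br\vv q^{\eta(\vv)-ctN}$.

Every other section maps to a nonzero section of $F$. We claim that the pairs consisting of $F$ and such a section may be assumed to have mass $\lesssim\br\uu q^{\eta(\uu)}$. For $r=2$ this holds for all bounded $\uu$, by \eqref{line} and \eqref{trivial}.

For $r\ge3$, choose $\beta<\beta'<\beta''<1$. Each $E$ has $q^{O(N^{1+\beta})}$ sections. So we may discard the cases where $F$ is unstable, by the observation above. We may discard those with $|D^\perp-\nu^\perp|^2\ge N^{1+\beta'}$, by \eqref{step} and \eqref{RR}. We may discard those with $t(F)\ge N^{\beta''}$, by \eqref{step} and Proposition \ref{crude}(2). The claim now follows by induction on $r$.

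By \eqref{step}, these sections contribute $\lesssim\br\vv q^{h^0(D)+\chi(\vv(-D))+\eta(\uu)}$. Put $y=D^\perp-\nu^\perp$, so that $\nu(\uu)^\perp=\nu^\perp-y/(r-1)$. We have $h^0(D)-\chi(\OO(D))\le\frac12|D^\perp|^2+O(N)$. Therefore \eqref{RR} gives
\[
h^0(D)+\eta(\uu)\le\eta(\vv)+\frac r{2(r-1)}|y|^2+O(N),\qquad \chi(\vv(-D))=\eta(\vv,t)-\frac r2|y|^2+O(N).
\]
The contribution is thus
\begin{equation}\label{outside}
\lesssim\br\vv\,q^{\eta(\vv)+\eta(\vv,t)}.
\end{equation}
With \eqref{eta}, this proves both bounds for bundles.

In general $E$ has colength $\ell=O(N^{1+\beta})$ in $E^{**}$, by \eqref{h0}. The two bounds acquire the factors $O(q^{-(r-2)\ell})$ and $O(q^{-(r-3)\ell})$.
\end{proof}

\begin{definition}
Fix an integral curve $Y_0\subset X$ and a constant $c_0>0$.
\begin{enumerate}
\item Let $\vv$ be a class with $\mu\asymp N$, let $I=I_W(D_I)$ be a rank one sheaf, and let $Y\ge Y_0$ be a divisor. These data have \emph{size at most} $w\ge\log^3N$ if $|\nu^\perp|$, $|\chi(\vv)|/N$, $\|D_I\|$, $\operatorname{length}(W)/N$ and $\deg Y$ are all at most $w$.
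\item A sheaf is \emph{good} if it has rank one, or if it is semistable with $t(E)\le N^{1/2}$.
\item A coherent sheaf on $Y$ is \emph{positive} if each of its quotients that is torsion free of rank one on $Y_0$ has $\chi\ge c_0N$.
\item A nonzero map $I\to E$ is \emph{saturated} if its cokernel is torsion free.
\end{enumerate}
\end{definition}

Positivity passes to quotients. We use it through the following fact, for data of size at most $N^{1/10}$:
\begin{equation}\label{positive}
\text{if $E|_Y$ is positive, $B$ is a rank one quotient of $E$, and $\Hom(I,B)\ne0$, then $\mu(B)\ge cN$.}
\end{equation}
Indeed, $c_1(B)-D_I$ is effective and has degree at least $cN$ on $Y_0$.

\begin{corollary}\label{tail}
Let $r\ge2$, let the size be at most $w\le N^{1/10}$, and let $T\ge Cw$ with $C$ large. Then
\[
\sum_{E\text{ good},\ t(E)\ge T}\frac{|\Hom(I,E)|}{|\Aut E|}\le\br\vv q^{-cTN}.
\]
If $r=2$, the same bound holds for the mass of all pairs $(E,s)$ with $E|_Y$ positive, $t(E)\ge T$ and $s\colon I\to E$ saturated.
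\end{corollary}

\begin{proof}
We have $\Hom(I,E)\subset H^0(E^{**}(-D_I))$, and after a twist we may take $D_I=0$. For $r\ge3$, apply Propositions \ref{crude}(2) and \ref{sections}.

Let $r=2$, and let $\OO(D)\subset E^{**}$ be maximal, of slope $t$. If $E$ is good, there are $q^{O(N)}$ maps landing in $\OO(D)$, and Proposition \ref{crude}(2) bounds their contribution. No such map is saturated.

Consider the other maps $s$. In both statements $2\mu-t\ge cN$, by semistability or by \eqref{positive}. The proof of \eqref{outside} in rank two needs only $t=O(N)$, and not semistability. If $E$ has colength $\ell$, the pairs $(E^{**},s)$ therefore have mass $\lesssim\br\vv q^{-2\ell-ctN+CwN}$. Moreover $\ell\le CtN$, by \eqref{h0} and $h^2(E^{**})\le C$.

Now count the subsheaves $E\subset E^{**}$ containing $s(I)$. Away from $W$ and the zeros of $s$, they correspond to quotients of a line bundle. The zeros of $s$ lie on a curve of degree $O(N)$. Evaluate the products of Theorem \ref{quot} at $u=q^{-2-\varepsilon}$, using the rank two factors only on this curve and on $W$. We get at most $q^{(2+\varepsilon)\ell+C_\varepsilon wN}$ subsheaves. A small $\varepsilon$ gives the result.
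\end{proof}

\section{The mass formula}\label{formula}
In this section we prove Theorem \ref{mass} by induction on the rank. We first relate sections in rank $r$ to sheaves and sections in rank $r-1$. We then show that $H^1(E)$ almost always comes from a curve of small degree. This lets us pass from sections back to sheaves.

\subsection{Preparations}
A \emph{weight} is a function $\phi(E|_Y)$ or $\psi(E|_Y,s|_Y)$ of isomorphism classes, of absolute value at most one, that vanishes unless $E|_Y$ is positive. Summing over the good sheaves of class $\vv$, put
\[
M(\vv,\phi)=\frac1{\br\vv}\sum_E\frac{\phi(E|_Y)}{|\Aut E|},\qquad
Q(\vv,I,\psi)=\frac{q^{-\chi(I,\vv)}}{\br\vv}\sum_E\sum_{0\ne s\colon I\to E}\frac{\psi(E|_Y,s|_Y)}{|\Aut E|}.
\]
Define $P(\vv,I,\psi)$ like $Q$, using only saturated maps. Let $\vv_j$ be $\vv$ with $c_2$ increased by $j$.

\begin{lemma}\label{poisson}
Let $r\ge2$, and let the size be at most $N^{1/20}$. Put $\uu=\vv-[I]$ and $I^\dagger=I(-K-Y)$. There is a weight $\hat\psi$, independent of $c_2$, such that
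\[
P(\vv,I,\psi)=M(\uu,\hat\psi_0)+q^{\chi(I^\dagger,\uu)}Q(\uu,I^\dagger,\hat\psi)+O(q^{-N^{1.2}}).
\]
Here $\hat\psi_0(\cG')=\hat\psi(\cG',0)$ is the mean of $\psi$ over $\Ext^1_Y(\cG',I|_Y)$. The weight $\hat\psi$ is supported on quotients of sheaves in the support of $\psi$.
\end{lemma}

\begin{proof}
Saturated maps correspond to extensions $0\to I\to E\to F\to0$. We first replace the condition that $E$ be good by the condition that $F$ be good. For $r=2$, a sheaf with $t(E)\le N^{1/2}$ is semistable, so Corollary \ref{tail} allows this. Let $r\ge3$.

Suppose that $E$ is good and $F$ is not. By Corollary \ref{tail} we may assume that $t(E)\le N^{1/4}$. Then $h^0(F)$ and $\hom(I,F(K))$ are $O(N^{5/4})$, and $\mu_{\min}(F)\ge\mu(E)$. By Proposition \ref{crude}, such $F$ have mass at most $\br\uu q^{-cN^{3/2}}$. By \eqref{ext} they are negligible.

Suppose that $F$ is good and $E$ is not. By \eqref{ext} and Corollary \ref{tail} we may assume that $t(F)\le N^{1/4}$. Then $t(E)\le N^{1/4}$, so $E$ is unstable. Let $B$ be its last Harder--Narasimhan quotient. The cokernel of $I\to B$ is a quotient of $F$. Hence $\mu(B)\ge cN$, unless $B$ has rank one and $I\to B$ is nonzero. In that case \eqref{positive} gives the same bound. So these $E$ are negligible, by Proposition \ref{crude}(3) and \eqref{h0}.

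Now fix $F$. The weight is a function on $\Ext^1(F,I|_Y)=\Ext^1_Y(F|_Y,I|_Y)$. There is an exact sequence
\[
\Ext^1(F,I)\to\Ext^1(F,I|_Y)\to\Ext^2(F,I(-Y))\to\Ext^2(F,I)\to0,
\]
whose third term is dual to $\Hom(I^\dagger,F)$. Fix a nontrivial additive character $\mathbf e$ of $\FF_q$. Let $\hat\psi(F|_Y,s|_Y)$ be the mean of $\psi(\xi)\mathbf e(\br{\xi,s|_Y})$ over $\xi\in\Ext^1_Y(F|_Y,I|_Y)$, where the pairing is Serre duality on $Y$. Orthogonality of characters gives
\[
\frac1{|\Hom(F,I)|}\sum_{\xi\in\Ext^1(F,I)}\psi(\xi|_Y)=q^{-\chi(F,I)}\sum_{s\in\Hom(I^\dagger,F)}\hat\psi(F|_Y,s|_Y).
\]
Sum over $F$, and use $\br\vv q^{\chi(I,\vv)}=\br\uu q^{-\chi(\uu,I)}$.
\end{proof}

\subsection{Bounding $H^1$}
For a good sheaf $E$, a divisor $D$ and an effective divisor $\Gamma$, put
\[
V=\Ext^1(E(D),\OO(K))=H^1(E(D))^*,\qquad V_\Gamma=\Hom(E(D),\omega_\Gamma).
\]
View $\omega_\Gamma=\OO(K+\Gamma)/\OO(K)$ as a sheaf of polar parts. Then $V_\Gamma\cap V_{\Gamma'}=V_{\min(\Gamma,\Gamma')}$. If $\|D\|+\deg\Gamma=o(N)$, semistability shows that $V_\Gamma$ injects into $V$, and that $H^2(E(D))=0$.

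\begin{lemma}\label{H1}
Let $r\ge2$, and let $(\vv,\OO(-D))$ have size at most $w\le N^{1/20}$. Call a good sheaf $E$ \emph{exceptional} unless $V=V_\Gamma$ for some $\Gamma$ of degree at most $Cw$. For a suitable $C$,
\[
\frac1{\br\vv}\sum_{E\text{ exceptional}}\frac{|V|}{|\Aut E|}\lesssim q^{-\chi(\vv(D))}+q^{-wN}.
\]
\end{lemma}

\begin{proof}
By Corollary \ref{tail} we may assume that $t(E)=O(w)$. Put $J=\OO(K-D)$. An element $\xi\in V$ gives an extension $0\to J\to\tilde E\to E\to0$ with $t(\tilde E)=O(w)$.

By Proposition \ref{sections} in rank $r+1$, the pairs $(E,\xi)$ with $\tilde E$ semistable have mass
\[
\lesssim\br{\tilde\vv}q^{\chi(J,\tilde\vv)}=\br\vv q^{-\chi(\vv(D))}.
\]
By Proposition \ref{crude}(3) and \eqref{h0}, those with $\tilde E$ unstable and $\mu_{\min}(\tilde E)\ge C_1w$ have mass at most $\br\vv q^{-wN}$, if $C_1$ is large. In every other case, as in the last proof, $\tilde E$ has a rank one quotient of slope less than $C_1w$ to which $J$ maps nontrivially. Then $\xi\in V_\Gamma$ for some $\Gamma$ of degree at most $C_2w$.

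It remains to see that $E$ is not exceptional if more than half of $V$ is of this last kind. Every $\xi$ is then a sum of two such elements, so it has a polar divisor of degree at most $2C_2w$. Let $\Gamma$ be the maximum of all these divisors. Along each component of $\Gamma$, the elements with a pole of smaller order form a proper subspace of $V$. Averaging over $V$ gives $\frac12\deg\Gamma\le2C_2w$.
\end{proof}

\subsection{Induction on the rank}
Put $\kappa_\infty=\lim_r\kappa_r$ and $d=\lceil2c_0N\rceil$.

\begin{proposition}\label{induction}
For every $r\ge1$ there is $0<\gamma_r\le1/20$ such that the following hold for data of rank $r$ and size at most $N^{\gamma_r}$.
\begin{enumerate}
\item $M(\vv,\phi)=O(1)$ and $M(\vv_1,\phi)-M(\vv,\phi)=O(q^{-N^{1+\gamma_r}})$.
\item The sequence $e_j=Q(\vv_j,I,\psi)$ satisfies $(\Pi e)_0=O(q^{-N^{1+\gamma_r}})$. If $r=1$, we assume here that $\psi$ is supported on sheaves on $Y$ with $h^1\le N^{1.1}$.
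\item Suppose that $\deg Y=O(\log N)$, and that $\phi$ is supported on bundles $\cG$ with $\cG(-d)$ globally generated. Then
\[
M(\vv,\phi)=\frac{q^{\chi(\OO_X)}}{q-1}\,\kappa_\infty(X\setminus Y)\sum_{\det\cG\cong L|_Y}\phi(\cG)m(\cG)+O(q^{-N^{\gamma_r}}).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $r=1$ and $\gamma_1=1/20$. The weight of $I_Z\otimes L$ depends only on $Z_Y$. By Theorem \ref{quot} and the Lang--Weil estimate, the weighted generating function of the $Z$ is holomorphic on $|u|\le q^{-7/4}$ apart from a simple pole at $q^{-2}$. It is $q^{O(\deg Y)}$ on the boundary. This gives (1) and (3). The support of $Z_Y$ has degree at most $h^0((I_Z\otimes L)\otimes\OO_Y)$, so (2) is Proposition \ref{base}.

Let $r\ge2$ and $\gamma=\gamma_{r-1}$. We show that $\gamma_r=\gamma/9$ works.

\textbf{Step 1: The nonzero frequencies.}
We claim that, for size at most $N^{\gamma/4}$,
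\begin{equation}\label{key}
P(\vv,I,\psi)=M(\uu,\hat\psi_0)+O(q^{-N^{1+\gamma/3}}).
\end{equation}
If $r=2$, first restrict $\psi$ to sheaves with $h^1\le N^{1.1}$. The weight $\hat\psi$ then has the same property. Since $h^1(E|_Y)\le h^1(E)$, Corollary \ref{tail} and \eqref{h0} show that this changes $P$ by $O(q^{-cN^{1.1}})$. In \eqref{key}, $\hat\psi_0$ refers to the restricted weight.

Put $J=\lfloor N^{1+\gamma/2}\rfloor$, and apply Lemma \ref{poisson} to $\vv_j$ for $-J\le j\le0$. By Propositions \ref{sections} and \ref{crude}(1), both $P(\vv_j,I,\psi)$ and $M(\uu_j,\hat\psi_0)$ are $q^{O(N^{1+\gamma/4})}$, uniformly in $j$. On the other hand,
\[
\chi(I^\dagger,\uu_j)=-j+O(N^{1+\gamma/4}).
\]
Hence $|Q(\uu_j,I^\dagger,\hat\psi)|\le q^{-J/3}$ for $j\le-J/2$. Statement (2) in rank $r-1$ and Lemma \ref{extra} now give $|Q(\uu,I^\dagger,\hat\psi)|\le q^{-J/4}$. Lemma \ref{poisson} at $j=0$ proves the claim.

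\textbf{Step 2: All sections.}
Let the size be at most $N^{\gamma/6}$, and put $T=N^{\gamma/5}$. A nonzero map $I\to E$ factors through its saturation $I'$. By Corollary \ref{tail} we may neglect the sheaves with $t(E)\ge T$. For the others $E^{**}/E$ has length $O(TN)$, so $I'$ has size $O(T)$. Therefore
\begin{equation}\label{saturate}
Q(\vv,I,\psi)=\sum_{I\subset I'}q^{\chi(I',\vv)-\chi(I,\vv)}P(\vv,I',\psi)+O(q^{-cTN}),
\end{equation}
where $I'$ runs over the $q^{O(TN)}$ inclusions of size $O(T)$. The coefficients are $q^{O(TN)}$ and do not depend on $c_2$. By \eqref{key} and statement (1) in rank $r-1$,
\begin{equation}\label{constant}
Q(\vv_1,I,\psi)-Q(\vv,I,\psi)=O(q^{-cTN}).
\end{equation}
This proves (2).

The same two facts give $P(\vv,I',\psi)=O(1)$. If $I$ is a line bundle, then $I'=I\otimes I_Z(\Gamma)$ with $Z\subset\Gamma$, and its coefficient is at most $q^{-cN\deg\Gamma-r\operatorname{length}Z}$. So \eqref{trivial} gives
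\begin{equation}\label{PQ}
Q(\vv,I,\psi)=P(\vv,I,\psi)+O(q^{-cN})=O(1)\qquad\text{for a line bundle }I.
\end{equation}

\textbf{Step 3: From sections to sheaves.}
Let the size be at most $N^{\gamma/9}$. Put $a=\lfloor N^{\gamma/8}\rfloor$ and $D=aH$, so that $\chi(\vv(D))\ge caN$. The zero section is negligible by Proposition \ref{crude}(1). Hence
\begin{equation}\label{moment}
\frac1{\br\vv}\sum_E\frac{\phi(E|_Y)\,q^{h^1(E(D))}}{|\Aut E|}=Q(\vv,\OO(-D),\phi)+O(q^{-caN})=O(1).
\end{equation}
Taking $\phi\ge0$ gives the first part of (1).

For the second part we remove the factor $q^{h^1}$. Define $b_\Gamma(E)$ by M\"obius inversion from
\[
|V_\Gamma|^{-1}=\sum_{0\le\Gamma'\le\Gamma}b_{\Gamma'}(E).
\]
It depends only on $E|_\Gamma$, and $|b_\Gamma|\le2^{\deg\Gamma}$. Suppose that $E$ is not exceptional, say $V=V_{\Gamma_E}$. Then $V_\Gamma=V_{\min(\Gamma,\Gamma_E)}$ for all $\Gamma$ of degree $O(a)$. For these $\Gamma$, it follows that $b_\Gamma=0$ unless $\Gamma\le\Gamma_E$. Thus $|V|\sum_{\deg\Gamma\le Ca}b_\Gamma=1$. By Lemma \ref{H1},
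\[
M(\vv,\phi)=\sum_{\deg\Gamma\le Ca}Q(\vv,\OO(-D),\phi b_\Gamma)+O(q^{-caN}).
\]
There are $q^{O(a^2)}$ terms, and $2^{-\deg\Gamma}\phi b_\Gamma$ is a weight on $Y+\Gamma$. So \eqref{constant} completes the proof of (1).

\textbf{Step 4: The constant.}
Let $Y$ and $\phi$ be as in (3). For any $\Gamma$, choose over $\overline\FF_q$ a pencil in $|H|$ with no member containing a component of $\Gamma$. Each member injects $\Hom(E(D+H),\omega_\Gamma)$ into $\Hom(E(D),\omega_\Gamma)$. If the first space is nonzero, the second must have larger dimension, since a pencil of square matrices has a singular member.

Apply this $a$ times. Use Lemma \ref{H1} at $2aH-Y$, and \eqref{moment} at $aH-Y$. We get
\[
\frac1{\br\vv}\sum_{H^1(E(2aH-Y))\ne0}\frac{|\phi(E|_Y)|\,q^{h^1(E(2aH-Y))}}{|\Aut E|}=O(q^{-a}).
\]
On the support of $\phi$ we have $H^1(\cG(2a))=0$, so $h^1(E(2a))\le h^1(E(2aH-Y))$. For the sheaves outside this sum, $H^1(E(2a))=0$ and the sections of $E(2a)$ surject onto those of $\cG(2a)$.

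Take $I=\OO(-2a)$. Let $\pi(\cG)\ge1/N$ be the fraction of sections of $\cG(2a)$ that vanish nowhere (Lemma \ref{sieve}). Put $\psi(\cG,s)=\phi(\cG)/\pi(\cG)$ for such sections and $\psi=0$ otherwise. Then $\psi/N$ is a weight, and $Q(\vv,I,\psi)=M(\vv,\phi)+O(Nq^{-a})$. By \eqref{PQ} and \eqref{key},
\[
M(\vv,\phi)=M(\uu,\hat\psi_0)+O(Nq^{-a}).
\]

Finally, count the extensions $0\to I|_Y\to\cG\to\cG'\to0$ of bundles on $Y$ in two ways:
\[
\sum_\cG\frac{q^{\chi(I|_Y,\cG)}\phi(\cG)}{|\Aut\cG|}=\sum_{\cG'}\frac{q^{-\chi(\cG',I|_Y)}\hat\psi_0(\cG')}{|\Aut\cG'|}.
\]
We have $\chi(I|_Y,\cG)+\chi(\cG',I|_Y)=(2r-1)\chi(\OO_Y)$. So this identity says that $\sum\phi(\cG)m(\cG)=\sum\hat\psi_0(\cG')m(\cG')$. Statement (3) follows from the same statement in rank $r-1$.
\end{proof}

\subsection{Counting bundles}

\begin{proof}[Proof of Theorem \ref{mass}]
First let $Y\ne0$, and let $Y_0$ be a component of $Y$. Take $N=\sqrt\Delta$, and twist by a multiple of $H$ so that $\mu\asymp N$ and $\chi(\vv)=O(N)$. Choose $c_0$ small. By Proposition \ref{crude}(2), the semistable sheaves that are not good are negligible. So Proposition \ref{induction}(3) proves the formula for torsion free sheaves, with $\kappa_\infty$ in place of $\kappa_r$.

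The generating function for torsion free sheaves is that for bundles times the series of Theorem \ref{quot} on $X\setminus Y$. This series and its inverse converge absolutely for $|u|<q^{-r-1}$. Its value at $q^{-2r}$ is $\prod_{j>r}\zeta_{X\setminus Y}(j)$. Dividing by it proves the theorem.

Now let $Y=0$. Let $\sigma\colon\tilde X\to X$ blow up a closed point $x$, with exceptional curve $\tilde Y$. Choose an ample class $\tilde H=a\sigma^*H-\tilde Y$. Bundles on $X$ are the bundles on $\tilde X$ that are trivial on $\tilde Y$. Moreover $m(\OO_{\tilde Y}^r)=\prod_{i=2}^r(1-q_x^{-i})^{-1}$ is the missing Euler factor of $\kappa_r$. If $\sigma^*E$ is $\tilde H$-semistable, then $E$ is semistable.

Conversely, suppose that $E$ is semistable and $\sigma^*E$ is $\tilde H$-unstable. For the Harder--Narasimhan filtration of $\sigma^*E$, partial summation gives $\sum_{i<j}r_ir_j(\nu_{ij}\tilde H)(\nu_{ij}\sigma^*H)\le0$. The quadratic form
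\[
D\mapsto D^2-2(D\tilde H)(D\,\sigma^*H)/(\tilde H\,\sigma^*H)
\]
is negative definite. So \eqref{filt} shows that the factors are bounded and that $\sum_{i<j}\chi(A_i,A_j)\le-c\Delta$. By \eqref{stratum}, these bundles are negligible.
\end{proof}

\begin{remark}\label{uniform}
The proof is uniform for $Y\ge Y_0$ of degree $O(\log\Delta)$. It also allows $\cG$ to range over any set whose twists satisfy the hypothesis of Proposition \ref{induction}(3).
\end{remark}

\section{Manin's conjecture}\label{points}
Let $\KK$ be the function field of a smooth projective geometrically connected curve $B/\FF_q$ of genus $g_B$. Let $C/\KK$ be smooth, projective and geometrically connected of genus $g\ge2$. Let $\pi\colon X\to B$ be a regular projective model of $C$, with fibres $F_\pp$.

Let $\cM$ be as in Theorem \ref{intro}, with determinant $\Lambda$. It is a smooth projective fine moduli space of dimension $(r^2-1)(g-1)$, and it is geometrically unirational. Its Picard group has an ample generator $\Theta$ with $\omega_\cM^{-1}\cong\Theta^2$ \cite{Ram,Hof}. At a smooth fibre, Siegel's formula and the Harder--Narasimhan stratification \cite{HN,DR} give
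\begin{equation}\label{siegel}
q_\pp^{-\dim\cM}\,\#\cM(\FF_\pp)=\zeta_{F_\pp}(2)\cdots\zeta_{F_\pp}(r)+O(q_\pp^{-2}).
\end{equation}

Fix an adelic metric on $\Theta$ with values in $q_\pp^{\mathbb Z}$. It defines a height $q^{h(x)}$, with $h(x)\in\mathbb Z$, and local measures $\omega_\pp$. Peyre's prediction for the number of points with $h=e$ in a compact open set $\Omega\subset\cM(\mathbb A_\KK)$ is $\tau(\Omega)q^{2e}$, where
\[
\tau=\zeta_B^*(1)\,q^{(1-g_B)\dim\cM}\prod_\pp(1-q_\pp^{-1})\,\omega_\pp.
\]
Let $\cT\subset\cM(\KK)$ be the set removed in Theorem \ref{intro}.

\begin{theorem}\label{manin}
The set $\cT$ is thin. For every compact open $\Omega$, as $e\to\infty$,
\[
\#\{x\in(\cM(\KK)\cap\Omega)\setminus\cT:\ h(x)=e\}\le(\tau(\Omega)+o(1))\,q^{2e}.
\]
If $r\le3$, equality holds.
\end{theorem}

\subsection{The thin set}
For a subbundle $E'\subset E$ of rank $r'$ on a curve of genus $g$, put $s(E')=r'\deg E-r\deg E'$. Then $\chi(E',E/E')=s(E')-r'(r-r')(g-1)$.

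\begin{lemma}\label{thin}
The set $\cT$ is thin, and its adelic closure has $\tau$-measure zero.
\end{lemma}

\begin{proof}
By stability, only finitely many ranks and degrees of $E'$ occur. Fix one. The space $\mathcal P$ of pairs $E'\subset E$ is parametrized by extensions of $E/E'$ by $E'$. If nonempty, it is therefore geometrically integral of dimension $\dim\cM+\chi(E',E/E')$, and it dominates a component of $\Pic(C)$ through $\det E'$.

If $\mathcal P\to\cM$ is not dominant, there is nothing to prove. Otherwise it is finite over a dense open set. Its separable degree is at least two, since $\mathcal P$ is not geometrically unirational. This proves thinness.

Choose a dominant geometric component of $\mathcal P\times_\cM\mathcal P$ other than the diagonal. Apply the Lang--Weil estimate to it and to $\mathcal P$, at the places that split completely in its field of definition. At these places, the image of $\mathcal P(\FF_\pp)$ misses a fixed positive fraction of $\cM(\FF_\pp)$. There are infinitely many such places.
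\end{proof}

\begin{lemma}\label{wall}
Fix a line bundle $L$ on $X$ extending $\Lambda$. The $H$-unstable bundles of determinant $L$ and discriminant $\Delta$ whose generic fibre lies in $\cM(\KK)\setminus\cT$ have mass $O(q^{(1-c)\Delta})$. There are none if $\Delta<-C$.
\end{lemma}

\begin{proof}
Let $f$ be the pullback of a class of degree one on $B$. For the Harder--Narasimhan filtration $E_\bullet$, write
\[
\nu_{ij}=(t_i+\dots+t_{j-1})f+\nu'_{ij},\qquad \nu'_{ij}H=0,\quad t_k>0.
\]
Let $s_k$ and $\chi_k$ be the invariants $s$ and $\chi$ of the generic fibre of $E_k\subset E$. By hypothesis $\chi_k\ge1$, so $0<s_k\le C\chi_k$. Since $Kf=2g-2$, formula \eqref{filt} becomes
\begin{align*}
\Delta&=2\sum_kt_ks_k+\sum_{i<j}r_ir_j|\nu'_{ij}|^2+\sum_i\frac r{r_i}\Delta_i,\\
\sum_{i<j}\chi(A_i,A_j)&=-\sum_kt_k\chi_k-\sum_{i<j}\frac{r_ir_j}2\Big(|\nu'_{ij}|^2-K\nu'_{ij}+\frac{\Delta_i}{r_i^2}+\frac{\Delta_j}{r_j^2}\Big)+O(1).
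\end{align*}
So $\Delta\ge-C$, the number of types is polynomial in $\Delta$, and the second line is at most $-c\Delta+C$. Each $A_i$ becomes bounded after a twist, with $N=\sqrt\Delta$. Hence \eqref{stratum} applies.
\end{proof}

\subsection{Local measures}
A \emph{model} of $x\in\cM(\KK_\pp)$ is a bundle $\cE$ on $X_\pp=X\times_B\operatorname{Spec}\OO_\pp$ with generic fibre $x$. It defines a lattice, and hence a norm, on the line
\[
\det T_x\cM=\det R\Gamma(\mathcal End\,\cE)^{-1}\otimes\det R\Gamma(\OO)\otimes\KK_\pp.
\]
We call this the \emph{determinant norm}. Fix a model $\cE_0$ of a point $x_0$, and put $\cG=\cE_0|_{kF_\pp}$. A \emph{lift} of $\cG$ is a bundle on $X_\pp$ with this restriction and with the same determinant as $\cE_0$.

\begin{lemma}\label{cell}
For large $k$, taking generic fibres identifies the isomorphism classes of lifts with a compact open neighbourhood $U(\cG)$ of $x_0$. These neighbourhoods shrink to $x_0$. The volume of $U(\cG)$ for the determinant norm is $m(\cG)$.
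\end{lemma}

\begin{proof}
Twist $\cE_0$ by a large multiple of $H$, and let $L$ be its determinant. On $F_\pp$ we then have $H^1(\cE_0)=H^0(L^{-1})=0$. By Lemma \ref{sieve} there are $r-1$ everywhere independent sections. Each lift is therefore an extension
\[
0\to\OO^{r-1}\to\cE_\xi\to L\to0,\qquad\xi\in\mathsf W=H^1(X_\pp,L^{-1})^{r-1},
\]
and $\mathsf W$ is a free $\OO_\pp$-module. If we lift the chosen sections of $\cE_0$, then $\xi$ agrees with $\xi_0$ on $kF_\pp$ up to a unit of $H^0(\OO_{kF_\pp})$. By the theorem on formal functions, we may rescale so that $\xi\to\xi_0$ as $k\to\infty$. So the generic fibres are stable and tend to $x_0$.

Scale an isomorphism between the generic fibres of two lifts so that it is integral and nonzero on $F_\pp$. It induces an endomorphism of $\cG$. For large $k$, formal functions show that its restriction to $F_\pp$ comes from $\End\cE_0=\OO_\pp$. Hence the lifts are isomorphic.

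Let $\mathsf W(\cG)\subset\mathsf W$ be the compact open set of classes that give lifts. Let $\pi_0>0$ be the fraction of $(r-1)$-tuples of sections of $\cG$ that are everywhere independent. Classes modulo $\pp^k$ correspond to the orbits, all free, of $\Aut\cG$ on pairs of such a tuple and an isomorphism $\det\cG\cong L|_{kF_\pp}$. By Riemann--Roch, $\mathsf W(\cG)$ has volume $\pi_0m(\cG)$.

The tangent sequence of the map $\xi\mapsto\cE_\xi$ is the cohomology sequence of
\[
0\to(L^{-1})^{r-1}\to\mathcal End\,\cE\xrightarrow{(\mathrm{ev},\,\mathrm{tr})}\cE^{r-1}\oplus\OO\to0.
\]
So $\mathsf W(\cG)\to\cM(\KK_\pp)$ is a submersion, with compact open image. Each fibre is the quotient by $\OO_\pp^\times$ of the set of integral tuples and determinant isomorphisms, and has volume $\pi_0$. The sequence is exact on $X_\pp$, so the Jacobian is a unit for the determinant norm. Fubini's theorem gives the volume $m(\cG)$.
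\end{proof}

Call $U(\cG)$ a \emph{cell} if the determinant norm on it is a constant multiple of the given metric on $\Theta^2$. Restricting the lifts to a thicker fibre partitions a cell into smaller cells. By compactness, every compact open subset of $\cM(\KK_\pp)$ is a finite disjoint union of cells.

\subsection{Bounding unstable fibres}
Let $F_\pp$ be smooth. Up to scaling, $x$ has a unique model with stable reduction. Langton's algorithm \cite{Lgt} reaches it from any model $\cE$, as follows.

Let $A\subset\cE|_{F_\pp}$ be the maximal destabilizing subbundle, with quotient $A'$. Replace $\cE$ by $\cE'=\ker(\cE\to A')$. Then $A'$ is a subbundle of $\cE'|_{F_\pp}$ with quotient $A$, and this subbundle determines $\cE$. The discriminant drops by $2s(A')\deg\pp>0$. Define the \emph{cost} of a model to be the sum of the numbers $2s(A')$ over all steps.

\begin{lemma}\label{langton}
Let $r\le3$. There are a proper closed subset $\Sigma\subset\cM$ and power series $a_Q(z)$, $b_Q(z)$ with nonnegative coefficients, satisfying $a_Q(1/Q)=O(Q^{-2})$ and $b_Q(1/Q)=O(Q^{-1})$, with the following property. If $Q=q_\pp$ is large, the series $\sum z^{\rm cost}$ over the models of $x$ with unstable reduction is majorized by $b_Q$. It is majorized by $a_Q$ if the reduction of $x$ is not in the closure of $\Sigma$.
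\end{lemma}

\begin{proof}
We bound the number of possible $A'$ in a given $\cE'|_{F_\pp}$ with $s(A')=s$. One of $A,A'$ is a line bundle, and by duality we may assume that it is $A'$. The bundle $A'^*\otimes\cE'|_{F_\pp}$ has degree $s$ and $\mu_{\min}\ge0$. So it has at most $s+r$ independent sections, and the number is $O(Q^{s+r+g})$.

For bounded $s$ we need a better bound. The tangent space to the scheme of subbundles is $H^0(R)$, where $R=A'^*\otimes A$ has rank at most two, degree $s$, and $\mu_{\min}>0$. We claim that $h^0(R)\le s$.

This is clear in rank one, since $g\ge1$. In rank two we may assume that $h^0(R)\ge2$. Over $\overline\FF_q$, some nonzero section then has a zero, since $R$ is not trivial. So $R$ is an extension of two line bundles of positive degree, and the claim follows. For fixed $s$ these schemes form a bounded family, so they have $O_s(Q^s)$ points.

Weighting by $Q^{-2s}$, one step contributes $O(Q^{-1})$ in total. Summing over sequences of steps gives $b_Q$. The pairs $E'\subset E$ with $s=1$ form a space of dimension at most $\dim\cM$. So outside a proper closed set $\Sigma$, a stable bundle has $O(1)$ such subbundles. The step adjacent to the stable model then contributes $O(Q^{-2})$, which gives $a_Q$.
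\end{proof}

\subsection{Counting rational points}

\begin{proof}[Proof of Theorem \ref{manin}]
Let $S$ be a large finite set of places. We assume that outside $S$ the fibres are smooth and the metric is the model metric. Let $U$ be a \emph{box}, defined by a cell $U(\cG_\pp)$ at each $\pp\in S$. Put $Y=\sum k_\pp F_\pp$ and $\cG=(\cG_\pp)$. Choose an extension $L_0$ of $\Lambda$ to $X$ that has the determinants of these cells.

Let $\cB(\Delta)$ be the set of bundles with restriction $\cG$, determinant in $L_0\otimes\pi^*\Pic B$ and discriminant $\Delta$, modulo the free action of $\Pic B$. All of them have automorphism group $\FF_q^\times$. Call a member \emph{standard} if it is stable on every fibre outside $S$.

By Lemma \ref{cell}, the standard members correspond bijectively to the points $x\in\cM(\KK)\cap U$. By Riemann--Roch for $R\pi_*\mathcal End\,\cE$, the degree of $\det T_x\cM$ for the determinant norms is $\Delta-(r^2-1)\chi(\OO_X)-(1-g_B)\dim\cM$. Rescaling a norm changes volume and height by inverse factors. Hence
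\[
m(\cG)\,q^{\Delta-(r^2-1)\chi(\OO_X)}=q^{2h(x)+(1-g_B)\dim\cM}\prod_{\pp\in S}\omega_\pp(U(\cG_\pp)).
\]

Since $\deg\Lambda$ is prime to $r$, every $\Delta\equiv(r-1)L_0^2\pmod2$ occurs numerically. It determines modulo $r$ the degree of $A$ in the determinant $L_0\otimes\pi^*A$. Fix that degree. There are $|\Pic^0B|$ choices of $A$, and each member of $\cB(\Delta)$ has $|\Pic^0B|$ representatives.

Theorem \ref{mass} now shows that $U$ contains a rational point. So the values of $\Delta$ correspond to all the integers $e=h(x)$. It also shows that the number of $H$-semistable members of $\cB(\Delta)$ is
\begin{equation}\label{count}
(\lambda_S+o(1))\,\tau(U)\,q^{2e}.
\end{equation}
Here $\lambda_S$ is an Euler product over $\pp\notin S$, and $\lambda_S\to1$ as $S$ grows, by \eqref{siegel}.

\textbf{The upper bound.}
By Lemma \ref{wall}, the $H$-unstable members with generic fibre outside $\cT$ are negligible. Every $\Omega$ is a finite disjoint union of boxes with $S$ as large as we please. So \eqref{count} gives the upper bound in every rank.

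\textbf{The lower bound.}
Let $r\le3$. By Lemma \ref{thin}, the boxes disjoint from $\cT\cup\Sigma(\KK)$ exhaust $\Omega$ in measure. We may assume that $U$ is such a box. Then Lemma \ref{wall} shows that \eqref{count} counts all of $\cB(\Delta)$, and that $\#\cB(\Delta')=O(q^{\Delta'})$ for every $\Delta'$. We must show that few members are not standard.

First let $\pp\notin S$ with $q_\pp\le\Delta^2$. Apply Remark \ref{uniform} to $Y+F_\pp$ and to the stable bundles on $F_\pp$. By \eqref{siegel}, the fraction of $H$-semistable members that are unstable on $F_\pp$ is $O(q_\pp^{-2})+O_U(q^{-\Delta^\epsilon})$. Summing over these places gives $O(\sum_{\pp\notin S}q_\pp^{-2})+o(1)$, where the first constant does not depend on $U$.

Next, apply Langton's algorithm at all places with $q_\pp>\Delta^2$. A member that is unstable at one of them is sent to $\cB(\Delta-j)$ for some $j>0$. Its generic fibre $x$ lies outside $\Sigma$ and has $h(x)=O(\Delta)$. So $x$ reduces into $\Sigma$ at $O(\Delta)$ places. By Lemma \ref{langton}, the number of preimages of a given member is at most the coefficient of $z^j$ in
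\[
\prod_{q_\pp>\Delta^2}\big(1+a_{q_\pp}(z^{\deg\pp})\big)\prod_{q^i>\Delta^2}\big(1+b_{q^i}(z^i)\big)^{C\Delta}.
\]
At $z=1/q$ this product is $1+O(1/\Delta)$. So there are $O(q^\Delta/\Delta)$ such members. Letting $S$ grow completes the proof.
\end{proof}

\begin{remark}\label{four}
The hypothesis $r\le3$ is used only in Lemma \ref{langton}. A stable bundle of degree one with $k$ independent sections contains a $\mathbb P^{k-1}$ of subbundles with $s=1$. For $r\ge4$ one can have $k\ge3$, and then the bound for $b_Q$ fails. The lower bound in higher rank would need an estimate on average over $x$ at places of large degree.
\end{remark}

\begin{example}[Genus two]
Let $g=2$ and $\deg\Lambda=1$. For $r=2$ and $q$ odd, $\cM$ is a smooth intersection of two quadrics in $\mathbb P^5$. For $r=3$, it is a Fano eightfold of Picard rank one, and $\cT$ consists of the bundles having a $\KK$-rational subbundle of degree zero. The subbundles of rank one give a proper closed subset, and those of rank two have $\chi=0$. In both cases Theorem \ref{manin} gives the Manin--Peyre formula for every constant field.
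\end{example}

\end{document}
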